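\documentclass[a4paper]{amsproc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Kbar}{\overline K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\Galk}{\mathcal G_K}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
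\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Log}{Log}

\title[Log $p$-divisible groups and $\cL$-invariants]
{Log $p$-divisible groups and the non-vanishing of $\cL$-invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an abelian variety over a $p$-adic field which has split semistable
reduction and can be defined over $\Qbar$. Kato's classification describes its log
$p$-divisible group by a monodromy map and a classical part. We show that, for an
algebraic uniformizer, the connected-\'etale sequence of the classical part is
non-split along every non-zero period of $A$. If $A$ is totally degenerate, its
$\cL$-invariant operator kills no non-zero period. It follows that every weight two
newform of trivial character which is split multiplicative at $p$ has a Galois
conjugate with non-zero $\cL$-invariant. If only one prime of the Hecke field lies
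above $p$, then all the conjugates have this property, as conjectured. The general
case of the conjecture is not settled here.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$, with ring of integers $\cO_K$ and residue
field $k$. Fix an algebraic closure $\Kbar$, put $\Galk=\mathrm{Gal}(\Kbar/K)$, and
let $\Qbar$ be the algebraic closure of $\Q$ in $\Kbar$. The valuation $v$ and the
logarithm $\log_p$ are normalized by $v(p)=1$ and $\log_p(p)=0$. Our main results
concern abelian varieties $A$ over $K$ subject to the following global condition.
\begin{itemize}
\item[($\ast$)] $A_{\Kbar}$ is the base change of an abelian variety over $\Qbar$.
\end{itemize}

The monodromy of a degenerating abelian variety records the valuations of its
periods, and it is always non-degenerate. The logarithms of the periods can vanish.
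We ask to what extent $(\ast)$ prevents this.

\subsection{The classical case: Tate curves}

For $\alpha\in K^\times$ with $v(\alpha)>0$, let $E_\alpha$ be the Tate curve with
period $\alpha$. Its $\cL$-invariant is $\cL(E_\alpha)=\log_p(\alpha)/v(\alpha)$.
The following theorem was conjectured by Manin and proved in \cite{BDGP}.

\begin{mainthm}[Barr\'e-Sirieix, Diaz, Gramain, Philibert]\label{A}
If $\alpha$ is algebraic over $\Q$, then $j(E_\alpha)$ is transcendental.
\end{mainthm}

In particular $\cL(E_\alpha)\neq0$ whenever $E_\alpha$ satisfies $(\ast)$.

\subsection{The logarithmic case: Kato's classical part}

Assume that $A$ has \emph{split semistable reduction}, i.e., semistable reduction
whose toric part is a split torus. Then $A^{\an}=G_K^{\an}/Y$, where $G$ is a
semi-abelian scheme over $\cO_K$ and $Y\subset G(K)$ is the \emph{period lattice}.
By the theorem of Bertapelle, Wang and Zhao \cite{BWZ}, the group $A[p^\infty]$
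extends to a unique dual representable log $p$-divisible group $H$ over $\cO_K$.
Given a uniformizer $\pi$, Kato \cite{Kato} attaches to $H$ a monodromy map
$\beta\colon H^\et(1)\to H^\circ$ and a classical $p$-divisible group $H^\cl$,
which is an extension of $H^\et$ by $H^\circ$. We thus have an exact sequence
\begin{equation}\label{e.cl}
0\to V_p(H^\circ)\to V_p(H^\cl)\to V_p(H^\et)\to0 .
\end{equation}
The $\Galk$-invariants of the last term are canonically $Y\otimes\Q_p$
(Lemma \ref{l.weights}).

\begin{mainthm}\label{B}
Assume that $A$ has split semistable reduction and satisfies $(\ast)$, and that
$\pi$ is algebraic over $\Q$. Then no non-zero $y\in Y$ lifts to a
$\Galk$-invariant vector of $V_p(H^\cl)$. In particular, if $A$ has bad reduction,
the connected-\'etale sequence of $H^\cl$ does not split up to isogeny over any
finite extension of $K$.
\end{mainthm}

\subsection{$\cL$-invariants}

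Suppose now that $A$ is \emph{split totally degenerate}, i.e., that $G$ is a split
torus. Dividing the logarithms of the periods by their valuations gives an operator
$\cL(A)\in\End(Y)\otimes K$ (Definition \ref{d.L}). It was introduced, for modular
abelian varieties, by Mazur, Tate and Teitelbaum \cite{MTT}. For $K=\Q_p$ its
determinant is the factor predicted at the exceptional zero of the $p$-adic
$L$-function. This factor is conjectured to be non-zero when $A$ comes from $\Q$,
see \cite{MTT,Gre}.

\begin{mainthm}\label{C}
Let $A\neq0$ be split totally degenerate and satisfy $(\ast)$.
\begin{enumerate}[(a)]
\item For every algebraic $\alpha\in K^\times$ with $v(\alpha)>0$, the operator
$\cL(A)-\log_p(\alpha)/v(\alpha)$ kills no non-zero element of $Y$. In particular
this holds for $\cL(A)$ itself.
\item If $Y\otimes K$ is a simple $\End(A)\otimes K$-module, then
$\det\cL(A)\neq0$.
\item Let $F\subset\End(A)\otimes\Q$ be a field of degree $\dim A$, with the same
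unit element. Then $\cL(A)$ is a non-zero element of $F\otimes_\Q K$.
\end{enumerate}
\end{mainthm}

Let $f$ be a weight two newform on $\Gamma_0(Np)$ with $p\nmid N$ and $a_p(f)=1$,
and let $F$ be its Hecke field. Each embedding $\iota\colon F\to\Qbar_p$ gives an
$\cL$-invariant $\cL_\iota(f)$ and a $p$-adic $L$-function $L_p(f,\iota,s)$, which
vanishes at $s=1$.

\begin{maincor}\label{D}
There is a prime $\mathfrak p\mid p$ of $F$ such that $\cL_\iota(f)\neq0$ for every
$\iota$ inducing $\mathfrak p$. For such $\iota$, if $p\geq5$ and $L(f,1)\neq0$,
then the zero of $L_p(f,\iota,s)$ at $s=1$ is simple. In particular, if only one
prime of $F$ lies above $p$, both conclusions hold for every $\iota$.
\end{maincor}

The degree of $F$ is arbitrary. For $F=\Q$ the corollary is the well-known
consequence of \cite{BDGP} and \cite{GS}, and this is the closest earlier result
that we know.

These results fall short of the full conjecture. If several primes of $F$ lie above
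$p$, we obtain non-vanishing at one of them only, and Example \ref{ex.limit} shows
why the method stops there. The corresponding problem for the $p$-adic logarithm of
a rational point is treated by Burungale, Skinner and Wan \cite{BSW} with the
$p$-adic analytic subgroup theorem. That theorem applies to algebraic points, and
the periods of $A$ are not expected to be algebraic.

Our only input from transcendence theory is Theorem \ref{A}. The point is that a
period along which the classical part splits produces a Tate curve with algebraic
period inside $A$. This reduction is short and may be known to experts, although we
know no reference for it. The decomposition of the periods on which it rests is
Raynaud's \cite{Ray}. Its compatibility with Kato's classification is the subject
of \cite{BCC,WZ}, and we prove the form that we need in Proposition
\ref{p.compare}.

The paper is organized as follows. Section \ref{s.classical} restates Theorem
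\ref{A}, and Section \ref{s.general} collects known facts on uniformization and log
$p$-divisible groups. In Section \ref{s.log} we determine the kernel of the
logarithm on the period lattice. Theorem \ref{B} is proved in Section \ref{s.B}.
Theorem \ref{C} and Corollary \ref{D} are proved in Section \ref{s.C}.

\section{Details on the classical case}\label{s.classical}

We use Theorem \ref{A} in the following form.

\begin{lem}\label{l.noTate}
Let $A$ be an abelian variety over $K$ satisfying $(\ast)$, and let
$\alpha\in K^\times$ be algebraic with $v(\alpha)>0$. Then $\Hom(E_\alpha,A)=0$.
\end{lem}

\begin{proof}
Write $A_{\Kbar}=A_0\otimes_{\Qbar}\Kbar$. The image of a non-zero homomorphism is
an elliptic curve $E'\subset A_{\Kbar}$ isogenous to $E_{\alpha,\Kbar}$. By
Poincar\'e's reducibility theorem, $E'$ is the image of an endomorphism of
$A_{\Kbar}$. Endomorphisms of abelian varieties do not change under extensions of
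algebraically closed fields \cite[\S3]{Con}, so $E'$ is defined over $\Qbar$. Its
torsion points are then algebraic. Hence its quotient $E_{\alpha,\Kbar}$ is also
defined over $\Qbar$, which contradicts Theorem \ref{A}.
\end{proof}

\section{General results}\label{s.general}

From now on $A$ has split semistable reduction. Condition $(\ast)$ is imposed only
where it is mentioned. For an abelian group $M$ we write $M_\Q=M\otimes\Q$.

\subsection{Raynaud's uniformization}

We refer to \cite[\S1]{BL} for the following facts. There is an exact sequence
\[0\to T\to G\to B\to0\]
of group schemes over $\cO_K$, with $T$ a split torus and $B$ an abelian scheme.
There is also a free subgroup $Y\subset G(K)$ of rank $\dim T$ such that
$A^\an=G_K^\an/Y$. The pair $(G,Y)$ is functorial in $A$.

Let $X_*=\Hom(\Gm,T)$. We have $B(K)=B(\cO_K)$, and $G(\cO_K)\to B(\cO_K)$ is
surjective because $T$-torsors over $\cO_K$ are trivial. So
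$G(K)/G(\cO_K)=T(K)/T(\cO_K)$. Hence there is a unique homomorphism
\[\val\colon G(K)\to X_{*,\Q}\]
with kernel $G(\cO_K)$ such that $\val(\lambda(a))=v(a)\lambda$ for all
$\lambda\in X_*$ and $a\in K^\times$. That $Y$ is a lattice means that
\begin{equation}\label{e.val}
\val\colon Y_\Q\to X_{*,\Q}\quad\text{is an isomorphism.}
\end{equation}

The group $G(\cO_K)$ is a compact commutative $p$-adic Lie group. It is therefore
the product of a finite group and a finite free $\Z_p$-module. The kernel of its
logarithm $\log_G\colon G(\cO_K)\to\Lie(G_K)$ is the torsion subgroup.

\subsection{Kummer theory}\label{s.kummer}

Let $\delta\colon G(K)\to H^1(K,V_pG)$ be the Kummer map. We use the same letter
for $\Gm$. Since
\[A[p^n](\Kbar)=\{x\in G(\Kbar): x^{p^n}\in Y\}/Y,\]
there is an exact sequence
\begin{equation}\label{e.VA}
0\to V_pG\to V_pA\to Y\otimes\Q_p\to0,
\end{equation}
and its connecting map sends $y\in Y$ to $\delta(y)$.

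For a crystalline representation $V$, let $H^1_f(K,V)\subset H^1(K,V)$ be the
subspace of classes of crystalline extensions of $\Q_p$ by $V$ \cite[\S3]{BK}.

\begin{lem}\label{l.kummer}
Let $\pi$ be a uniformizer of $K$.
\begin{enumerate}[(a)]
\item For $g\in G(\cO_K)$ we have $\delta(g)\in H^1_f(K,V_pG)$. Moreover
$\delta(g)=0$ if and only if $g$ is a torsion point.
\item If $c\colon\Q_p(1)\to V_pG$ is $\Galk$-equivariant and
$c_*\delta(\pi)\in H^1_f(K,V_pG)$, then $c=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The point $g$ defines a $1$-motive $[\Z\to G]$ over $\cO_K$. The rational Tate
module of its $p$-divisible group is crystalline, and it is the extension with
class $\delta(g)$.

The Kummer sequences give an injection
$\varprojlim_nG(K)/p^n\to H^1(K,T_pG)$. The group $G(\cO_K)$ is a direct factor of
$G(K)$, because the quotient is free. By the structure of $G(\cO_K)$ recalled
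above, an element has torsion image in $\varprojlim_nG(\cO_K)/p^n$ only if it is
itself torsion.

(b) If $c\neq0$, then $c$ is injective. The extension with class $c_*\delta(\pi)$
then contains the extension with class $\delta(\pi)$ as a subrepresentation. The
latter is $V_pE_\pi$, which is not crystalline \cite[Ex.~3.9]{BK}.
\end{proof}

\subsection{The log $p$-divisible group of $A$}\label{s.kato}

The filtration $T_K[p^\infty]\subset G_K[p^\infty]\subset A[p^\infty]$ shows that
$A[p^\infty]$ has semistable reduction in the sense of de Jong
\cite[\S2]{dJ}. By \cite[\S5]{BWZ}, it is the generic fiber of a unique dual
representable log $p$-divisible group $H$. The connected part of $H$ is
$H^\circ=G[p^\infty]^\circ$, and $H^\et=H/H^\circ$ is a classical \'etale
$p$-divisible group. Put $V^\circ=V_p(H^\circ)$ and $V^\et=V_p(H^\et)$, so that
\begin{equation}\label{e.VH}
0\to V^\circ\to V_pA\to V^\et\to0
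\end{equation}
is exact and $V^\et$ is unramified.

Fix a uniformizer $\pi$ and let $(H^\cl,\beta)$ be the pair given by Kato's
classification. We need only its description on Galois representations
\cite[\S6.1]{BWZ}. The sequence \eqref{e.VH} is the Baer sum of \eqref{e.cl} and
the push-out of
\begin{equation}\label{e.Vpi}
0\to V^\et(1)\to V_pE_\pi\otimes V^\et\to V^\et\to0
\end{equation}
along $V_p(\beta)\colon V^\et(1)\to V^\circ$.

\begin{lem}\label{l.weights}
\leavevmode
\begin{enumerate}[(a)]
\item The surjection $V^\et\to Y\otimes\Q_p$ induces an isomorphism
$(V^\et)^{\Galk}\simeq Y\otimes\Q_p$.
\item Every $\Galk$-equivariant map $\Q_p(1)\to V_pG$ factors through $V_pT$. Thus
it is given by an element of $X_*\otimes\Q_p$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The kernel of the surjection is $W=V_p(B[p^\infty]^\et)$. As $B(k)$ is finite,
$\mathrm{Frob}-1$ is injective on $W$, hence bijective. Frobenius acts trivially on
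$Y\otimes\Q_p$, and the snake lemma gives the result.

(b) Suppose that there is a non-zero map $\Q_p(1)\to V_pB$. By Tate's theorem
\cite[Thm.~4]{Tate} and Cartier duality, it gives a non-zero homomorphism
$B^\vee[p^\infty]\to\Q_p/\Z_p$ over $\cO_K$. This factors through the \'etale
quotient, so Frobenius has the eigenvalue $1$ on $V_p(B^\vee[p^\infty]^\et)$. This
contradicts the finiteness of $B^\vee(k)$.
\end{proof}

\section{The logarithm on the period lattice}\label{s.log}

Let $\alpha\in K^\times$ with $v(\alpha)>0$. Using $\val$, we see that the map
$(g,\lambda)\mapsto g\cdot\lambda(\alpha)$ induces an isomorphism
$G(\cO_K)_\Q\oplus X_{*,\Q}\simeq G(K)_\Q$.

\begin{defn}
Let $\Log_\alpha\colon G(K)_\Q\to\Lie(G_K)$ be the unique $\Q$-linear map which
extends $\log_G$ and kills $\lambda(\alpha)$ for every $\lambda\in X_*$. We write
$\ell_\alpha$ for its restriction to $Y_\Q$.
\end{defn}

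\begin{prop}\label{p.kernel}
There is a canonical isomorphism $\Hom(E_\alpha,A)_\Q\simeq\ker(\ell_\alpha)$.
\end{prop}

\begin{proof}
Put $M=\{\lambda\in X_*:\lambda(\alpha)\in Y\}$. We compare both sides with $M_\Q$.

For $\lambda\in M$, the composite $\Gm^\an\to G_K^\an\to A^\an$ kills $\alpha^\Z$.
It therefore induces a homomorphism $E_\alpha^\an\to A^\an$, which is algebraic by
rigid GAGA. Its differential at the origin is that of $\lambda$, so it is non-zero
if $\lambda\neq0$. Conversely, by functoriality of the uniformization, a
homomorphism $E_\alpha\to A$ lifts to a homomorphism $\Gm\to G$ which sends
$\alpha$ into $Y$. The lift factors through $T$, since $\Hom(\Gm,B)=0$. Thus
$M\simeq\Hom(E_\alpha,A)$.

The map $M_\Q\to Y_\Q$, $\lambda\mapsto\lambda(\alpha)$, is injective because
$v(\alpha)\neq0$. Its image lies in $\ker(\ell_\alpha)$ by definition. Now let
$y\in Y$ satisfy $\ell_\alpha(y)=0$. Choose $n\geq1$ such that
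$y^n=g\cdot\lambda(\alpha)$ with $g\in G(\cO_K)$ and $\lambda\in X_*$. Then
$\log_G(g)=0$, so $g^m=1$ for some $m\geq1$. Hence $y^{mn}=(m\lambda)(\alpha)$ and
$m\lambda\in M$. This proves that $M_\Q\simeq\ker(\ell_\alpha)$.
\end{proof}

\begin{cor}\label{c.inj}
If $A$ satisfies $(\ast)$ and $\alpha$ is algebraic, then $\ell_\alpha$ is
injective.
\end{cor}

\begin{proof}
Combine Proposition \ref{p.kernel} with Lemma \ref{l.noTate}.
\end{proof}

\section{The classical part}\label{s.B}

\subsection{Comparison with Raynaud's decomposition}

Fix a uniformizer $\pi$. Let
\[e,\ e^\cl\colon\ Y\otimes\Q_p=(V^\et)^{\Galk}\to H^1(K,V^\circ)\]
be the connecting maps of \eqref{e.VH} and \eqref{e.cl}, respectively. Let
$i\colon V^\circ\to V_pG$ be the inclusion. Every $y\in Y$ can be written uniquely
as
\[y=g_y\cdot\lambda_y(\pi),\qquad g_y\in G(\cO_K),\quad\lambda_y\in X_*,\]
and then $\ell_\pi(y)=\log_G(g_y)$.

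\begin{prop}\label{p.compare}
For every $y\in Y$ we have $i_*e^\cl(y)=\delta(g_y)$.
\end{prop}

\begin{proof}
The identity of $V_pA$ gives a morphism from \eqref{e.VH} to \eqref{e.VA}. Hence
\[i_*e(y)=\delta(y)=\delta(g_y)+(\lambda_y)_*\delta(\pi).\]

On the other hand, the connecting map of a Baer sum is the sum of the connecting
maps. That of \eqref{e.Vpi} sends the invariant vector $y$ to
$\delta(\pi)\otimes y$. By Section \ref{s.kato}, we get
\[i_*e(y)=i_*e^\cl(y)+b_*\delta(\pi),\]
where $b\colon\Q_p(1)\to V_pG$ is the map $t\mapsto i(V_p(\beta)(t\otimes y))$. It
is equivariant, so $b\in X_*\otimes\Q_p$ by Lemma \ref{l.weights}(b). Comparing the
two formulas, we find
\[i_*e^\cl(y)-\delta(g_y)=(\lambda_y-b)_*\delta(\pi).\]

The class $e^\cl(y)$ is crystalline, because $H^\cl$ is a $p$-divisible group over
$\cO_K$. The class $\delta(g_y)$ is crystalline by Lemma \ref{l.kummer}(a). So the
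left-hand side lies in $H^1_f(K,V_pG)$. Lemma \ref{l.kummer}(b) now gives
$b=\lambda_y$, and both sides vanish.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

Suppose that $y\in Y$ lifts to an invariant vector of $V_p(H^\cl)$, that is,
$e^\cl(y)=0$. By Proposition \ref{p.compare} and Lemma \ref{l.kummer}(a), the point
$g_y$ is torsion. Thus $\ell_\pi(y)=0$. Since $\pi$ is algebraic, Corollary
\ref{c.inj} shows that $y$ is the zero element of $Y$.

If $A$ has bad reduction, then $Y\neq0$, and so $e^\cl\neq0$. Restriction to a
finite extension of $K$ is injective on $H^1(K,V^\circ)$, as $V^\circ$ is a
$\Q_p$-vector space. Hence \eqref{e.cl} stays non-split over every finite
extension. A splitting of the connected-\'etale sequence of $H^\cl$ up to isogeny
would split \eqref{e.cl}, so there is none. \qed

\section{Non-vanishing of $\cL$-invariants}\label{s.C}

In this section $A$ is split totally degenerate. Then $G=T$, and we have
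$T(K)=X_*\otimes K^\times$ and $\Lie(T_K)=X_*\otimes K$. In these terms
$\val=1\otimes v$ and
\begin{equation}\label{e.Log}
\Log_\alpha=1\otimes\Bigl(\log_p-\frac{\log_p(\alpha)}{v(\alpha)}\,v\Bigr).
\end{equation}
Indeed, the right-hand side extends the logarithm of $T(\cO_K)$ and kills every
$\lambda(\alpha)$. In particular $\Log_p=1\otimes\log_p$.

\begin{defn}\label{d.L}
The \emph{$\cL$-invariant operator} of $A$ is
\[\cL(A)=\val^{-1}\circ\,\ell_p\colon\ Y\otimes K\to X_*\otimes K\to Y\otimes K,\]
where $\ell_p$ and the isomorphism \eqref{e.val} are extended $K$-linearly.
\end{defn}

An endomorphism of $A$ lifts to an endomorphism of $T$ preserving $Y$, and this
lift acts on $X_*\otimes K^\times$ through the first factor. Therefore $\cL(A)$
commutes with $\End(A)$.

\subsection{Proof of Theorem \ref{C}}

(a) By \eqref{e.Log}, on $Y_\Q$ we have
\[\cL(A)-\frac{\log_p(\alpha)}{v(\alpha)}=\val^{-1}\circ\,\ell_\alpha .\]
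This map is injective by Corollary \ref{c.inj}. The last assertion is the case
$\alpha=p$.

(b) The kernel of $\cL(A)$ is an $\End(A)\otimes K$-submodule of $Y\otimes K$. It
is a proper submodule by (a), so it is zero.

(c) The space $Y_\Q$ has dimension $\dim A=[F:\Q]$, so it is a line over $F$. Thus
$Y\otimes K$ is free of rank one over $F\otimes_\Q K$. The operator $\cL(A)$ is
linear over this ring, hence it is multiplication by one of its elements. That
element is non-zero by (a). \qed

\subsection{Proof of Corollary \ref{D}}

Take $K=\Q_p$, and let $A$ be the base change to $\Q_p$ of the quotient $A_f$ of
$J_0(Np)$. It satisfies $(\ast)$, has dimension $[F:\Q]$, and carries an action of
$F$ up to isogeny. Since $p\nmid N$ and $a_p(f)=1$, it is split totally degenerate
\cite{DR,GS}. By Theorem \ref{C}(c),
\[\cL(A)=(\cL_{\mathfrak p})_{\mathfrak p}\in
F\otimes\Q_p=\prod_{\mathfrak p\mid p}F_{\mathfrak p}\]
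has a non-zero component $\cL_{\mathfrak p}$.

We check that these components are the usual $\cL$-invariants. Choose a non-zero
$y\in Y$, and use $y$ and $\val(y)$ as $F$-bases of $Y_\Q$ and $X_{*,\Q}$. The
$\mathfrak p$-part of \eqref{e.VA} then exhibits the $\mathfrak p$-adic
representation of $f$, restricted to $\mathcal G_{\Q_p}$, as an extension of
$F_{\mathfrak p}$ by $F_{\mathfrak p}(1)$. Its class is the image $q_{\mathfrak p}$
of $y\in X_*\otimes\Q_p^\times$ in
\[H^1(\Q_p,F_{\mathfrak p}(1))=
F_{\mathfrak p}\otimes_{\Z_p}\varprojlim_n\Q_p^\times/(\Q_p^\times)^{p^n}.\]
By the choice of bases, $v(q_{\mathfrak p})=1$ and
$\log_p(q_{\mathfrak p})=\cL_{\mathfrak p}$. The $\cL$-invariant of such an
extension is defined to be $\log_p(q_{\mathfrak p})/v(q_{\mathfrak p})$
\cite[\S3]{GS}. So $\cL_\iota(f)=\iota(\cL_{\mathfrak p})$ for every $\iota$
inducing $\mathfrak p$, and the first assertion follows.

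For $p\geq5$, the theorem of Greenberg and Stevens \cite{GS} states that
\[L_p'(f,\iota,1)=\cL_\iota(f)\cdot\iota\bigl(L(f,1)/\Omega_f^+\bigr),\]
where $\Omega_f^+$ is the period used to normalize $L_p$ and
$L(f,1)/\Omega_f^+\in F$. The right-hand side is non-zero if $L(f,1)\neq0$ and
$\iota$ induces $\mathfrak p$. Finally, if $\mathfrak p$ is the only prime above
$p$, then every $\iota$ induces it. \qed

\subsection{The remaining case}

The following example shows that the vanishing of one component of $\cL(A)$ does
not produce a Tate curve. So Theorem \ref{A} cannot be applied in the same way to
treat every prime above $p$.

\begin{ex}\label{ex.limit}
Let $F$ be a totally real field with at least two primes above $p$, and let
$\mathfrak d$ be its different. Let $T$ be the split torus over $\Z_p$ with
$X_*=\mathfrak d^{-1}$. The trace form identifies its character group with $\cO_F$.
For $\xi\in\mathfrak d^{-1}\otimes(1+2p\Z_p)$, put
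\[q=(1\otimes p)\cdot\xi\in T(\Q_p),\]
and let $Y$ be the $\cO_F$-module generated by $q$. The period pairing
$\cO_F\times\cO_F\to\Q_p^\times$ depends only on the product of its arguments, so
it is symmetric. Its valuation is $(a,b)\mapsto\mathrm{Tr}(ab)$, which is positive
definite. Hence $T^\an_{\Q_p}/Y$ is an abelian variety $A$ \cite[\S2]{BL}, and
$\cO_F$ acts on it.

We have $\cL(A)=(1\otimes\log_p)(\xi)$, which can be any element of
$2p\,\mathfrak d^{-1}\otimes\Z_p$. Choose it with one component zero and another
non-zero. Then $\cL(A)-c$ is a non-zero element of $F\otimes K$ for every finite
extension $K/\Q_p$ and every $c\in K$. It therefore kills no non-zero element of
the $F$-line $Y_\Q$. By Proposition \ref{p.kernel}, no Tate curve over $K$ has a
non-zero homomorphism to $A_K$.

For real multiplication over $\Q_p$, what remains of the conjecture is to show that
abelian varieties of this kind never come from $\Q$.
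\end{ex}

\end{document}
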